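\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[toc,page]{appendix}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\title{Numerical integration of Schr\"odinger maps with jumps\\ at optimal rate and quasi-linear cost}
\author{Claude}
\date{Autonomous unpublished manuscript}
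\begin{document}
\maketitle

\begin{abstract}
We construct an explicit method for the periodic Schr\"odinger map (SM) equation which converges for all data of bounded variation without antipodal jumps. This class is scaling-critical and contains the tangents of all closed vortex filaments of finite total curvature without cusps, in particular polygons. From $N$ samples of the data, the method computes the filament with uniform error $\mathcal O(N^{-1}\log N)$ and its tangent with $L^2$-error $\mathcal O(N^{-1/2}\log N)$, in $\mathcal O(N\log^6N)$ operations. The errors are measured up to a shift of the arclength parameter, which tends to zero and can be omitted for piecewise Lipschitz data. Both rates and the cost are optimal up to logarithms. The method reduces the dispersive phase modulo $2\pi$ in terms of the quasi-momentum of the Hasimoto transform. This replaces the SM equation by a non-stiff isospectral flow of polygons, whose vector field is evaluated by Toeplitz products. The analysis rests on an $L^2$-stability estimate for the SM flow which is Lipschitz up to logarithms and requires neither solution to be smooth.
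\end{abstract}

\tableofcontents

\section{Introduction}
The Schr\"odinger map (SM) equation
\begin{align}\label{SM}
\T_t=\T\wedge\T_{xx},\qquad \T(0,\cdot)=\T_0:\mathbb T\to\mathbb S^2,\qquad \mathbb T=\mathbb R/(2\pi\mathbb Z),
\end{align}
governs the magnetization of an isotropic ferromagnetic ring, and also the tangent $\T=\X_x$ of a curve moving by the vortex filament equation $\X_t=\X_x\wedge\X_{xx}$. In both settings discontinuous data are of particular interest. They represent sharp domain walls \cite{GMI} and filaments with corners, for which the simulations of Jerrard \& Smets \cite{JS15} and de la Hoz \& Vega \cite{HV} show Talbot revivals and fractal trajectories. Our aim is to compute such solutions with guaranteed accuracy.

The finite difference scheme of Buttke \cite{Bu} and the Runge--Kutta scheme of \cite{HV} require $\Delta t\lesssim(\Delta x)^2$, hence at least of order $N^3$ operations on $N$ grid points. Semi-implicit methods without this restriction were given by E \& Wang \cite{EW} and Xie et al.\ \cite{Xie}, and integrable flows of polygons were studied in \cite{DS,Ho,PSW}. Banica, Maierhofer \& Schratz \cite{BMS} used the Hasimoto transform \cite{Ha}, which leads to the cubic nonlinear Schr\"odinger (NLS) equation, to build a low-regularity integrator. They proved its convergence for $\T_0\in H^{5/2+}$ and pointed to the gap between the solutions known to exist and those which can be computed. To our knowledge no error estimate is available, for any method, once $\T_0$ has a jump.

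A jump is invariant under the scaling of \eqref{SM} and does not belong to $H^{1/2}$. Smoothing it at scale $1/N$ gives an NLS solution with mass of order $N$, and the usual stability constants grow at least exponentially with the mass. The analytical theory meets the same obstacle. Equation \eqref{SM} is globally well-posed in $H^k$, $k\ge2$, and has weak solutions in $H^1$ (see \cite[section 1.2]{JS12} and \cite{CET}). Jerrard \& Smets proved an $L^2$-stability estimate modulo translations when one of the two solutions lies in $H^3$ \cite{JS12}, and constructed generalized solutions for closed Lipschitz curves \cite{JS15}. Infinite polygonal lines with decaying angles were treated by Banica \& Vega \cite{BV}; see \cite{BLTV,DMV} for the recent state of this theory.

Our starting point is an observation about the linear equation. The group $e^{it\partial_x^2}$ multiplies the $k$-th Fourier mode by $e^{-itk^2}$. Reducing $tk^2$ modulo $2\pi$ therefore gives a bounded generator with the same effect at time $t$. We show that this reduction has a counterpart for \eqref{SM} with large data, in which $k$ is replaced by the Floquet quasi-momentum. The result is a polynomial differential equation for the edges of an equilateral $N$-gon which can be integrated in $\mathcal O(\log N)$ explicit steps. For every $\T_0$ of bounded variation without antipodal jumps, its output satisfies
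\begin{align*}
\|\X(t,\cdot+v_Nt)-\X^N\|_{L^\infty}\lesssim N^{-1}\log N,\qquad \|\T(t,\cdot+v_Nt)-\T^N\|_{L^2}\lesssim N^{-1/2}\log N,
\end{align*}
at a total cost of $\mathcal O(N\log^6N)$ operations (Thm.~\ref{main}). Here $v_N\to0$, and we may take $v_N=0$ for piecewise Lipschitz data. No method based on $N$ samples achieves better exponents (Prop.~\ref{lower}).

The error analysis compares the exact and the numerical solution by a single Cauchy integral. The same argument gives an estimate of Jerrard--Smets type, with a logarithmic loss, in which both data may have jumps (Cor.~\ref{rough}). It also identifies the object being computed as the limit of smooth solutions.

Several ingredients are classical. These are the Lax pair and the generation of isospectral flows from the monodromy matrix \cite{FT}, Sym's formula \cite{Sym}, the Floquet theory of closed curves \cite{GS,CI}, and the description of periodic flows by contour integrals of the quasi-momentum \cite{FM}. Conserved spectral quantities were used for low-regularity bounds in \cite{KVZ}, and a Riemann--Hilbert formulation of the periodic NLS equation was given in \cite{DFL}. Our fast algorithm combines the product tree of \cite{WP} with the transposition technique of \cite{BLS}. Integrability has also been used to avoid time stepping in \cite{ACD}, for equations such as Benjamin--Ono which possess an explicit solution formula.

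\section{The Hasimoto transform and the quasi-momentum}\label{sec2}
Throughout we take $t\geq0$ and $\X(0,x)=\int_0^x\T_0$. Lebesgue norms refer to $x\in[0,2\pi]$, and inner products are linear in the first argument. Constants $c,C>0$ depend only on the parameter $\alpha$ below, and $C_t$ stands for $e^{C(1+t)}$.

\begin{definition}
For $\alpha\in(0,1)$, let $\cB_\alpha$ be the set of right-continuous maps $\T:\mathbb T\to\mathbb S^2$ whose variation, in the geodesic distance, is at most $\pi-\alpha$ on every open interval of length $\alpha$.
\end{definition}

Every map of bounded variation without antipodal jumps lies in some $\cB_\alpha$, and the total variation is at most $C$ on $\cB_\alpha$. We \emph{complete} the graph of $\T$ by filling each jump with the shortest geodesic. Let $d(\T,\tilde\T)$ be the infimum of $\sup_r(|x(r)-\tilde x(r)|+|\T(r)-\tilde\T(r)|)$ over monotone, periodic, Lipschitz parametrizations of the two completed graphs. Since $|\T(x)-\tilde\T(x)|$ is at most $d$ plus the variation of $\T$ on $[x-d,x+d]$, we have $\|\T-\tilde\T\|_{L^1}\le Cd(\T,\tilde\T)$.

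For $h=2\pi/N\le\alpha/4$, let $\T^h(x)=\T(jh)$ on $[jh,(j+1)h)$. Then $\T^h\in\cB_{\alpha/2}$ and
\begin{align}\label{sample}
\|\T^h-\T\|_{L^1}\le Ch,\qquad d(\T^h,\T)\to0\quad\text{as }h\to0 .
\end{align}
Indeed, on each cell the two completed graphs can be matched to within $h$ plus $C$ times the variation that remains after removing the largest jump. In particular $d(\T^h,\T)=\mathcal O(h)$ if $\T$ is piecewise Lipschitz with finitely many pieces. Traversing each jump of $\T^h$ smoothly along its geodesic, over an interval of length $h/2$, gives smooth maps in $\cB_{\alpha/2}$ which also satisfy \eqref{sample}.

Let $\sigma$ be the vector of Pauli matrices and $\sS=\T\cdot\sigma$. For $\lambda=\xi+iy\in\mathbb C$ consider
\begin{align}\label{lin}
\psi_x=-i\lambda\sS\psi,
\end{align}
with propagator $\Phi(x,x',\lambda)$, monodromy $\sM(x,\lambda)=\Phi(x+2\pi,x,\lambda)$ and discriminant $\Delta(\lambda)=\frac12\tr\sM$. We have $\det\Phi=1$, $\Phi(\bar\lambda)^*=\Phi(\lambda)^{-1}$ and $|\Phi|\le e^{|y||x-x'|}$.

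Along the completed graph, let $\chi\in\mathbb C^2$ be a unit vector with $\sS\chi=\chi$ and $\dd\chi=\frac12(\dd\sS)\chi$. This is the spinor form of the parallel frame. In the basis it defines, \eqref{lin} becomes the Zakharov--Shabat system of the Hasimoto transform. After one period $\chi$ is multiplied by $e^{2\pi i\theta}$, where $\theta\in\mathbb R$ is determined modulo $1$.

\begin{lemma}[Quasi-momentum]\label{quasi}
There is an integer $y_0\ge1$, depending only on $\alpha$, with the following property. For $\T\in\cB_\alpha$ and $y\ge y_0/2$, the matrix $\sM$ has an eigenvalue $\mu$ with $|\mu|\ge2$. The corresponding solution $\psi$ of \eqref{lin} satisfies $\langle\psi,\chi\rangle\ne0$ on the completed graph. The function
\[
P(\lambda):=\frac{i}{2\pi}\oint\dd\log\langle\psi,\chi\rangle ,
\]
where the integral is over one period, is analytic and satisfies
\begin{align}\label{Pbound}
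|P(\lambda)-\lambda|\le C,\qquad \mu=e^{-2\pi ip},\quad p:=P-\theta .
\end{align}
For two maps in $\cB_\alpha$ we have $|P-\tilde P|(2iy_0)\le Cd(\T,\tilde\T)$.
\end{lemma}
\begin{proof}
For a solution $\psi$, let $\mathbf n=\langle\sigma\psi,\psi\rangle/|\psi|^2\in\mathbb S^2$ and let $\phi$ be the angle between $\mathbf n$ and $\T$. For constant $\T$, $\tan(\phi/2)$ is proportional to $e^{-2yx}$. In general, therefore,
\[
\dd\phi\le|\dd\T|-2y\sin\phi\,\dd x .
\]
Let $y\sin(\alpha/4)\ge\pi/\alpha$. Then $\phi$ cannot rise from $\alpha/4$ to $\pi-\alpha/2$. On an interval of length $w<\alpha$ it increases by at most $\pi-\alpha$. On an interval of length $w\geq\alpha$, on which it stays between these two values, it increases by at most $2\pi w/\alpha-2yw\sin(\alpha/4)\le0$. Hence a solution starting with $\phi\le\alpha/4$ keeps $\phi\le\pi-\alpha/2$. Along it,
\begin{align}\label{dlog}
\dd\log\langle\psi,\chi\rangle=-i\lambda\,\dd x+\omega(\mathbf n,\T)\cdot\dd\T,\qquad \omega=\frac{\langle\psi,\sigma\chi\rangle}{2\langle\psi,\chi\rangle},\qquad |\omega\cdot\dd\T|=\tfrac12\tan(\phi/2)|\dd\T| .
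\end{align}
So $|\langle\psi,\chi\rangle|$ grows by a factor of at least $e^{2\pi y-C}$ per period, and $|\mu|\ge2$ for large $y$. The direction of $\psi$ converges to that of the dominant Floquet solution, which therefore obeys the same bound on $\phi$. Now \eqref{Pbound} follows from \eqref{dlog}.

At $\lambda=2iy_0$ the matrices $\sM,\tilde\sM$ are bounded, Lipschitz in $x$, differ by at most $C\|\T-\tilde\T\|_{L^1}$, and have separated eigenvalues. Thus $|\omega-\tilde\omega|\le Cd$ along nearly optimal parametrizations, and $\tilde\omega$ has variation at most $C$. The last claim follows from
\[
\oint\omega\cdot\dd\T-\oint\tilde\omega\cdot\dd\tilde\T=\oint(\omega-\tilde\omega)\cdot\dd\T-\oint(\T-\tilde\T)\cdot\dd\tilde\omega.\qedhere
\]
\end{proof}

We set $P(\bar\lambda)=\overline{P(\lambda)}$. Call a measurable map $\T:\mathbb T\to\mathbb S^2$ \emph{admissible} if it has the same discriminant as some element of $\cB_\alpha$. Using the functions $P,p$ of that element, we define for $|y|\ge y_0/2$
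\begin{align}\label{Qdef}
\sQ(x,\lambda)=\frac{i(\sM-\Delta)}{\sin2\pi p},\qquad\text{so that}\quad \sQ^2=I,\quad \sM=e^{-2\pi ip\sQ},\quad \sQ_x=-i\lambda[\sS,\sQ],\quad \sQ(\bar\lambda)=\sQ(\lambda)^*.
\end{align}
The next lemma contains all the regularity that we shall use at positive times.

\begin{lemma}\label{iso}
For admissible $\T$, $|y|\ge y_0/2$, $x\in[0,2\pi]$ and $a\in\mathbb R$,
\[
|\sQ|\le C,\quad |\Phi(x,0)e^{ixP\sQ(0)}|\le C,\quad \|\sQ-\sS\|_{L^2}\le C|y|^{-1/2},\quad \|\T(\cdot+a)-\T\|_{L^2}\le C|a|^{1/2}.
\]
\end{lemma}
\begin{proof}
By symmetry let $y>0$. The first bound follows from $|\sM|\le e^{2\pi y}\le C|\mu|$ and $|\mu|\geq2$. Let $\Pi_\pm=(I\pm\sQ)/2$. The second follows from $|\Phi(x,0)\Pi_+(0)|\le Ce^{xy}$ and
\[
|\Phi(x,0)\Pi_-(0)|=|\mu|^{-1}|\Phi(x,2\pi)\Pi_-(0)|\le Ce^{-xy}.
\]
For the two Floquet solutions $\psi_\pm$ we have $\partial_x\log|\psi_\pm|=y\,\mathbf n_\pm\cdot\T$, so
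\[
y\int_0^{2\pi}(1\mp\mathbf n_\pm\cdot\T)\,\dd x=2\pi y-\log|\mu|\le C .
\]
Since $|(\sQ-\sS)\psi_\pm|^2=2(1\mp\mathbf n_\pm\cdot\T)|\psi_\pm|^2$ and $|\Pi_\pm|\le C$, the third bound follows. It gives $\|\sQ_x(\cdot,iy)\|_{L^2}\le Cy^{1/2}$. The choice $y=1/|a|$ yields the fourth bound for small $a$, and for other $a$ it is trivial.
\end{proof}

\subsection{Properties of the SM equation}
Smooth data give global smooth solutions of \eqref{SM}, which conserve $\int\T\,\dd x$ and $\int|\T_x|^2\dd x$ \cite[section 1.2]{JS12}. Equation \eqref{SM} reads $\sS_t=-i(\sS\sS_x)_x$. This is the compatibility condition $\sV_x+i\lambda[\sS,\sV]=-i\lambda\sS_t$ for \eqref{lin} and
\begin{align}\label{lax}
\psi_t=\sV\psi,\qquad \sV=2i\lambda^2\sS-\lambda\sS\sS_x .
\end{align}
Let $\Psi(t,x,\lambda)$ be the common matrix solution with $\Psi(0,0,\lambda)=I$. It is entire in $\lambda$, has determinant one and satisfies $\Psi(\bar\lambda)^*=\Psi(\lambda)^{-1}$. Write $\sM_\circ,\sQ_\circ$ for the matrices $\sM,\sQ$ of the initial data at $x=0$. Then
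\begin{align}\label{sym}
\Psi(x,0)=I,\qquad i\partial_\lambda\Psi(x,0)=\X(x)\cdot\sigma,\qquad \Psi(x+2\pi,\lambda)=\Psi(x,\lambda)\sM_\circ(\lambda),
\end{align}
where $t$ is suppressed. The second identity follows by differentiating \eqref{lin} and \eqref{lax} at $\lambda=0$, and the third from uniqueness for these equations.

\section{The continuous setting: Stability at critical regularity}
We first isolate the properties of $\Psi$ which the numerical solution will share with the exact one.

\begin{definition}\label{evol}
Let $\T_0\in\cB_\alpha$ have quasi-momentum $P$, and let $K\ge2y_0$. Let $\X$ be an arclength parametrized curve with $2\pi$-periodic tangent $\T$. We call $\X$ a \emph{$K$-evolution of $\T_0$ at time $t$} if \eqref{lin} has a matrix solution $\Psi(x,\lambda)$ of determinant one, analytic near $\{|\xi|\le K\}$, which satisfies \eqref{sym} and, for $|\xi|\le K$,
\begin{itemize}
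\item[(a)] $|\Psi(4t\xi,\lambda)|\le C_t$ for $|y|\le y_0$;
\item[(b)] $W(x,\lambda):=\Psi(x,\lambda)\,e^{i(xP-2tP^2)\sQ_\circ}$ obeys $|W|\le C_t$ for $|y|\ge y_0$, $x\in\mathbb R$.
\end{itemize}
\end{definition}

By \eqref{sym}, $\T$ is admissible and $\sQ=\Psi\sQ_\circ\Psi^{-1}$. Moreover
\begin{align}\label{Wper}
W(x+2\pi)=W(x)e^{2\pi i\theta\sQ_\circ},\qquad W(x)=\Phi(x,0)e^{ixP\sQ(0)}W(0),
\end{align}
so by Lemma~\ref{iso} it suffices to check (b) at $x=0$. Property (a) expresses that waves with spectral parameter $\xi$ travel with velocity $4\xi$.

\subsection{A priori bounds for smooth solutions}
\begin{proposition}\label{smooth}
If $\T_0\in\cB_\alpha$ is smooth, then $\X(t,\cdot)$ is a $K$-evolution of $\T_0$ for every $K\geq 2y_0$, with constants independent of $K$ and of the derivatives of $\T_0$.
\end{proposition}
\begin{proof}
By symmetry we consider $y\ge0$. We first show that
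\[
\Lambda:=\sup\{|W(x,\lambda)|:x\in\mathbb R,\ y\ge y_0\}
\]
is finite. In this step only, the $\mathcal O$-constants depend on the solution on $[0,t]$.

The matrix $\sV'=\sV+\frac12\sS\sS_t$ satisfies $\sV'_x+i\lambda[\sS,\sV']=\mathcal O(1)$. Integrating $\partial_{x'}\big(\Phi(x+2\pi,x')\sV'(x')\Phi(x',x)\big)$ over a period gives $[\sV',\sM]=\mathcal O(e^{2\pi y})$, hence $[\sV,\sQ]=\mathcal O(1)$. Thus $\sV=a\sQ+\mathsf B$, where $a$ is a scalar and $\mathsf B=\mathcal O(1)$ anticommutes with $\sQ$. Squaring gives $a^2=-4\lambda^4+\mathcal O(|\lambda|^2)$. So for large $|\lambda|$ we have $a=\pm2i\lambda^2+\mathcal O(1)$ and $\sQ=\pm\sS+\mathcal O(|\lambda|^{-1})$. The sign is $+$ by Lemma~\ref{iso} and connectedness. Now \eqref{dlog} gives $P^2=\lambda^2+\mathcal O(1)$, while the Floquet solutions satisfy $\partial_t\psi_\pm=\pm2i\lambda^2\psi_\pm+\mathcal O(|\psi_\pm|)$. Hence $W(0,\cdot)$ is bounded, and $1\le\Lambda<\infty$ by \eqref{Wper}.

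By the Phragm\'en--Lindel\"of principle, $\Lambda$ is also the supremum over the line $y=y_0$. Fix $\xi_0$ and $x$ with $|x-4t\xi_0|\le\pi$. On the strip $0\le y\le2y_0$ the function $\log|\Psi(x,\lambda)|$ is subharmonic and grows at most quadratically. It vanishes for $y=0$, where $\Psi$ is unitary. Since
\[
\Im(xP-2tP^2)=(x-4t\,\Re P)\,\Im P,
\]
\eqref{Pbound} shows that on $y=2y_0$ it is at most $\log\Lambda+C(1+t)(1+|\xi-\xi_0|)$. Seen from $\xi_0+iy$ with $y\le y_0$, the harmonic measure of this upper line has mass at most $1/2$ and decays exponentially. Therefore
\begin{align}\label{half}
\log|\Psi(x,\xi_0+iy)|\le\tfrac12\log\Lambda+C(1+t),\qquad 0\le y\le y_0 .
\end{align}
The same bound follows for $W(x,\xi_0+iy_0)$, and by \eqref{Wper} it extends to all $x\in\mathbb R$. Thus $\log\Lambda\le\frac12\log\Lambda+C(1+t)$, which proves (b). Then \eqref{half} proves (a).
\end{proof}

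\subsection{Comparison of two evolutions}
Given two admissible maps, let $\cA Z=\tilde\sS Z-Z\sS$. For each $x$ this operator on $2\times2$ matrices is self-adjoint for the Hilbert--Schmidt product, and $\cA^3=4\cA$. We need the following analogue of Bessel's inequality.

\begin{lemma}\label{bessel}
Let $K\geq2$, and let $\rho$ be a positive measure on $\{|\xi|\le K,\ |y|\le y_0\}$ with mass at most $C$ on each vertical strip of width one. If $Z_x(x,\zeta)=-i\zeta\cA Z(x,\zeta)$, then
\[
\Big\|\int\cA Z(\cdot,\zeta)\,\dd\rho(\zeta)\Big\|_{L^2}\le C\log K\,\|Z(0,\cdot)\|_{L^2(\rho)} .
\]
\end{lemma}
\begin{proof}See Appendix~\ref{appA}.\end{proof}

\begin{theorem}[Comparison]\label{comp}
Let $\X,\tilde\X$ be $K$-evolutions of $\T_0,\tilde\T_0\in\cB_\alpha$ at time $t$, and let $\delta_q=\|\T_0-\tilde\T_0\|_{L^q}$. There is $v\in\mathbb R$, depending only on the data, with $|v|\le Cd(\T_0,\tilde\T_0)$ and
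\begin{align}
\|\X-\tilde\X(\cdot+vt)\|_{L^\infty}&\le C_t\big(\delta_1\log K+K^{-1}\big),\label{cX}\\
\|\T-\tilde\T(\cdot+vt)\|_{L^2}&\le C_t\big(\min\{\delta_1^{1/2},\delta_2\log K\}+K^{-1/2}\big)\log K .\label{cT}
\end{align}
\end{theorem}
\begin{proof}
\emph{Step 1: The spectral data.} Let $\Gamma$ be the part in $\{|\xi|\le K\}$ of the two lines $y=\pm y_0$ and the segments $\{\xi\in\mathbb Z+\frac12,\ |y|\le y_0\}$. Put $\varepsilon=|\sM_\circ-\tilde\sM_\circ|$. Duhamel's formula
\begin{align}\label{duh}
\tilde\sM_\circ-\sM_\circ=-i\lambda\int_0^{2\pi}\tilde\Phi(2\pi,x)\big((\tilde\T_0-\T_0)\cdot\sigma\big)\Phi(x,0)\,\dd x
\end{align}
gives $\varepsilon\le C\min(1,|\lambda|\delta_1)$ for $|y|\le2y_0$. For $y_0\le y\le2y_0$ we have
\[
2(\Delta-\tilde\Delta)=(\mu-\tilde\mu)\big(1-(\mu\tilde\mu)^{-1}\big),
\]
hence $|\mu-\tilde\mu|+|\sQ_\circ-\tilde\sQ_\circ|\le C\varepsilon$. So $\eta:=\tilde p-p$ lies within $C\varepsilon$ of an integer there. We fix the integer part of $\tilde\theta$ by $|\Re\eta(2iy_0)|\le\frac12$, so that $|\eta(2iy_0)|\le C\delta_1$, and set
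\[
b=\tilde\theta-\theta=\tilde P-P-\eta,\qquad v=4b .
\]
By Lemma~\ref{quasi}, $|b|\le Cd(\T_0,\tilde\T_0)\le C$ and $\eta$ is bounded on $y\geq y_0$. By continuity the integer near $\eta$ is zero as long as $|\lambda|\delta_1\le c$. Let $g=\varepsilon+|\eta|$ on the horizontal part of $\Gamma$, and $g=\varepsilon$ on the vertical part. We have shown that
\begin{align}\label{g1}
g(\zeta)\le C\min(1,|\zeta|\delta_1),\qquad\text{hence}\qquad \|g/\zeta\|_{L^2(\Gamma)}\le C\delta_1^{1/2}.
\end{align}

We also need a bound in terms of $\delta_2$. Pair \eqref{duh} with a matrix $H(\zeta)$, and form $\cA$ with the initial data. Since $(\tilde\T_0-\T_0)\cdot\sigma=\cA I=\frac14\cA^3I$, we obtain
\[
\zeta^{-1}\langle\tilde\sM_\circ-\sM_\circ,H\rangle=-\frac i4\int_0^{2\pi}\langle\cA^2I,\cA Z\rangle\,\dd x,\qquad Z=\tilde\Phi(x,2\pi,\bar\zeta)H(\zeta)\Phi(x,0,\bar\zeta)^{-1}.
\]
Here $Z_x=-i\bar\zeta\cA Z$. Lemma~\ref{bessel} and duality give $\|\varepsilon/\zeta\|_{L^2(\Gamma)}\le C\delta_2\log K$. On the line $y=y_0$, the harmonic measure from $2iy_0$ is $\dd\varpi=y_0\,\dd\xi/(\pi|\lambda|^2)$. The identity $\int\eta^2\dd\varpi=\eta(2iy_0)^2$ yields
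\[
\int|\eta|^2\dd\varpi\le2\int(\Im\eta)^2\dd\varpi+C\delta_1^2 .
\]
As $|\Im\eta|\le C\varepsilon\le C$ on this line, we conclude that
\begin{align}\label{g2}
\|g/\zeta\|_{L^2(\Gamma)}\le C(\delta_2\log K+K^{-1/2}).
\end{align}

\emph{Step 2: A bounded function with small jumps.} Let $x\in[0,2\pi]$ and $\tilde x=x+vt$. From now on $\cA$ is formed with $\T$ and $\tilde\T(\cdot+vt)$. Let $2\pi n_k$ be a multiple of $2\pi$ nearest to $4tk$; note that $n_0=0$. On the square $\Omega=\{|\xi|,|y|\le K\}$ define
\[
D(x,\lambda)=\begin{cases}
\tilde\Psi(\tilde x+2\pi n_k)\,\Psi(x+2\pi n_k)^{-1},&|\xi-k|<\frac12,\ |y|<y_0,\\[1mm]
\tilde\Psi(\tilde x)\,E\,e^{-2it\eta(2P+\eta)\sQ_\circ}\,\Psi(x)^{-1},&|y|>y_0,
\end{cases}
\]
where $E=\frac12(I+\tilde\sQ_\circ\sQ_\circ)$. This matrix satisfies $\tilde\sQ_\circ E=E\sQ_\circ$, and $|E-I|\le C\varepsilon$ on $|y|=y_0$. The function $D$ is analytic off $\Gamma$ and solves $D_x=-i\lambda\cA D$.

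By (a) and the bound on $\Phi$, both factors in the first line are at most $C_t$. In the second line, substituting $\tilde P=P+\eta+b$ and $v=4b$ gives
\[
D=\tilde W(\tilde x)\,E\,e^{-i(x(\eta+b)+2tb^2)\sQ_\circ}\,W(x)^{-1}.
\]
Hence $|D|\le C_t$ on $\Omega$. For $|y|>y_0$ we also have $\tilde\sQ D=D\sQ$, so Lemma~\ref{iso} gives
\begin{align}\label{AD}
\|\cA D(\cdot,\lambda)\|_{L^2}\le C_t(1+|y|)^{-1/2}\qquad\text{on }\Omega .
\end{align}

By \eqref{sym} and \eqref{Qdef}, the jump $J$ of $D$ across an edge of the $k$-th cell equals, up to sign, $\tilde\Psi(\tilde x+2\pi n_k)(F-I)\Psi(x+2\pi n_k)^{-1}$, where
\[
F=\begin{cases}\tilde\sM_\circ^{\,n_{k+1}-n_k}\,\sM_\circ^{\,n_k-n_{k+1}}&\text{on the right edge},\\[1mm]
E\,e^{i\eta(2\pi n_k-4tP-2t\eta)\sQ_\circ}&\text{on the horizontal edges}.\end{cases}
\]
Both $n_{k+1}-n_k$ and $2\pi n_k-4tP$ are bounded by $C(1+t)$. Therefore $|J|\le C_tg$ on $\Gamma$.

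\emph{Step 3: Cauchy's formula.} By \eqref{sym}, $D(x,0)=I$ and $i\partial_\lambda D(x,0)=(\tilde\X(\tilde x)-\X(x))\cdot\sigma$. Hence
\begin{align*}
(\tilde\X(\tilde x)-\X(x))\cdot\sigma&=\frac1{2\pi}\int_\Gamma J\,\frac{\dd\zeta}{\zeta^2}+\frac1{2\pi}\oint_{\partial\Omega}D\,\frac{\dd\zeta}{\zeta^2},\\
(\tilde\T(\tilde x)-\T(x))\cdot\sigma=\cA I&=\frac1{2\pi i}\int_\Gamma\cA J\,\frac{\dd\zeta}{\zeta}+\frac1{2\pi i}\oint_{\partial\Omega}\cA D\,\frac{\dd\zeta}{\zeta}.
\end{align*}
The first identity and \eqref{g1} give \eqref{cX}. In the second, Lemma~\ref{bessel} bounds the $L^2$-norm of the first term by $C_t\log K\,\|g/\zeta\|_{L^2(\Gamma)}$, and \eqref{AD} bounds that of the second term by $C_tK^{-1/2}$. With \eqref{g1} and \eqref{g2} this proves \eqref{cT}.
\end{proof}

We can now specify the solution which our scheme approximates.

\begin{cor}[Solutions with jumps]\label{rough}
Let $\T_0\in\cB_\alpha$. Let $\T_0^n$ be smooth maps in a fixed class $\cB_\beta$ with $d(\T_0^n,\T_0)\to0$. The corresponding solutions $(\X^n,\T^n)$ converge in $L^\infty\times L^2$, locally uniformly in $t$. Their limit $(\X,\T)$ does not depend on the sequence, and we call it the solution with data $\T_0$. Theorem~\ref{comp} remains valid when either evolution is replaced by such a solution. In particular, two solutions with data in $\cB_\alpha$ satisfy
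\[
\|\T(t)-\tilde\T(t,\cdot+vt)\|_{L^2}\le C_t\,\delta_2\log^2(2+\delta_2^{-1}).
\]
\end{cor}
\begin{proof}
Apply Prop.~\ref{smooth} and Thm.~\ref{comp} to two members of the sequence, with $K=2y_0+\delta_1^{-1}$. The shift tends to zero, and can be removed because $\X^n$ is $1$-Lipschitz and $\T^n$ obeys the last bound of Lemma~\ref{iso}. So the sequence is Cauchy. Interlacing two sequences shows that the limit is unique. By section~\ref{sec2} there is such a sequence in $\cB_{\alpha/2}$, and \eqref{cX}, \eqref{cT} pass to the limit along a subsequence on which $v$ converges. Finally take $K=2y_0+\delta_2^{-2}$.
\end{proof}

\begin{remark}
If $\T_0\in H^k$ with $k=1$ or $2$, we may approximate in $H^k$. The limit is then a weak solution of finite energy, and for $k=2$ it is the usual unique solution. For a closed curve and a test field $\varphi$, the limit satisfies the identity
\[
\frac{\dd}{\dd t}\int_0^{2\pi}\varphi(\X)\cdot\T\,\dd x=-\int_0^{2\pi}D(\operatorname{curl}\varphi)(\X):\T\otimes\T\,\dd x
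\]
which underlies the weak formulation of \cite{JS15}. Indeed, after averaging over the base point, a smooth solution satisfies it up to an error $\mathcal O\big(|\int\T_0|\,(1+\|\partial_x\T_0\|_{L^2})\big)$. This is $\mathcal O(h^{1/2})$ for the smooth approximations of section~\ref{sec2}.
\end{remark}

\section{Critical regularity: A non-stiff integrator for the SM equation}
We now construct an evolution of the sampled data $\T_0^h$ which is again an equilateral $N$-gon. Let $N$ be a power of two, large in terms of $\alpha$, and let $h=2\pi/N$ and $K=N/8$. We use the preceding results for the class $\cB_{\alpha/2}$. In this section $\Delta,P,p,\theta,\sM_\circ,\sQ_\circ$ belong to $\T_0^h$.

\subsection{Reduction of the phase}
The quasi-momentum has branch points in the strip $|y|<y_0$, so we first choose contours which avoid them. Given an integer $m$, let $\xi_k$ maximize
\[
\min_{l\in\mathbb Z,\ |l|\le my_0}|\Delta(\xi+il/m)^2-1|\qquad\text{over}\qquad\xi\in[k-\tfrac34,k-\tfrac14]\cap\tfrac1m\mathbb Z ,
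\]
and let $R_k=[\xi_k,\xi_{k+1}]\times[-y_0,y_0]$. The origin is an interior point of $R_0$.

\begin{lemma}\label{rungs}
There is $c>0$ such that, for all $m$ sufficiently large in terms of $\alpha$, we have $|\Delta^2-1|\ge c$ within distance $2/m$ of $\bigcup_k\partial R_k$. The function $P$ continues analytically to this neighbourhood, with $|P-\lambda|\le C$ and $P(\bar\lambda)=\overline{P(\lambda)}$. For every map with discriminant $\Delta$, \eqref{Qdef} holds there with $|\sQ|\le C$.
\end{lemma}
\begin{proof}
Consider the entire functions $\Delta(k+\cdot)^2-1$, for all $k$ and all data in the class. They form a normal family, and have modulus at least $9/16$ on $|y|\ge y_0/2$. A limit of such functions is not identically zero, so it has no zero on some segment $\xi+i[-y_0,y_0]$ with $\xi\in[-\frac34,-\frac14]$. By compactness each member of the family has modulus at least $4c$ on one such segment, with $c$ uniform. The derivatives are uniformly bounded, and the first claim follows for large $m$.

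We continue $p$ downwards along each vertical segment by $\cos2\pi p=\Delta$. Then $|p'|\le C$. On the real axis $\sM\in SU(2)$, so $p$ is real there. By Schwarz reflection the continuation agrees with our definition in the lower half-plane. The bound on $\sQ$ follows from $|\sin2\pi p|^2\ge c$.
\end{proof}

Let $2\pi n_k$ again be a multiple of $2\pi$ nearest to $4tk$, and let $2\pi l_k$ be one nearest to $2tk^2-2\pi n_k(k-\theta)$. Near $\partial R_k$ we define the \emph{reduced phase}
\begin{align}\label{fk}
f_k=2tP^2-2\pi n_kp-2\pi l_k .
\end{align}
It differs from $2t(P-k)^2+(4tk-2\pi n_k)(P-k)$ by a constant of modulus at most $\pi$. Together with \eqref{Qdef} this gives the two properties on which the method is built:
\begin{align}\label{fprop}
|f_k|\le C(1+t),\qquad e^{if_k\sQ_\circ}=e^{2itP^2\sQ_\circ}\,\sM_\circ^{\,n_k}.
\end{align}

\subsection{An isospectral flow of polygons}
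For $2\times2$ matrices $\sS_j$, $j\in\mathbb Z/N\mathbb Z$, put
\[
\sL_j(\lambda)=\cos(h\lambda)-i\sin(h\lambda)\sS_j,\qquad \sM_j=\sL_{j+N-1}\cdots\sL_{j+1}\sL_j .
\]
If the $\sS_j$ represent the edge directions of a polygon with edge length $h$, then $\sM_j$ is its monodromy at the $j$-th vertex. Let $\nu$ be the sum, over $|k|\le K$, of the complex measures $if_k\,\dd\zeta/(2\pi\sin2\pi p)$ on the positively oriented contours $\partial R_k$, and let
\[
\ell(F)=i\int F(\zeta)\,\frac{h^2}{\sin^2h\zeta}\,\dd\nu(\zeta).
\]
This linear functional is determined once and for all by the data and by $t$. We evolve the edges and the first vertex $\mathbf x_0$ in an auxiliary time $s\in[0,1]$ by the polynomial system
\begin{align}\label{ode}
\dot\sS_j=h^{-1}\ell(\sM_{j+1}-\sM_j),\qquad \dot{\mathbf x}_0\cdot\sigma=\ell(\sM_0-\Delta),\qquad \sS_j(0)=\T_0(jh)\cdot\sigma,\quad \mathbf x_0(0)=0 .
\end{align}

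\begin{proposition}\label{poly}
The solution of \eqref{ode} exists for all $s$ and describes a polygon with edge length $h$. The vector $\sum_j\sS_j$ and the discriminant are conserved. The polygon at $s=1$ is a $K$-evolution of $\T_0^h$ at time $t$.
\end{proposition}
\begin{proof}
\emph{The Lax form.} Let
\[
\kappa(\zeta,\lambda)=h\cot h(\zeta-\lambda)-h\cot h\zeta=\frac{h\sin h\lambda}{\sin h\zeta\,\sin h(\zeta-\lambda)},\qquad \sV_j(\lambda)=\int(\sM_j-\Delta)(\zeta)\,\kappa(\zeta,\lambda)\,\dd\nu(\zeta).
\]
We have $\sM_{j+1}\sL_j=\sL_j\sM_j$ and $\sL_j(\lambda)=\sin(h\lambda)(\cot h\lambda-i\sS_j)$. Hence
\[
\sM_{j+1}(\zeta)\sL_j(\lambda)-\sL_j(\lambda)\sM_j(\zeta)=\frac{\sin h(\zeta-\lambda)}{\sin h\zeta}\,(\sM_{j+1}-\sM_j)(\zeta).
\]
Integrating against $\kappa\,\dd\nu$ shows that \eqref{ode} implies
\begin{align}\label{dlax}
\dot\sL_j=\sV_{j+1}\sL_j-\sL_j\sV_j .
\end{align}
This computation is valid for arbitrary matrices $\sS_j$ and with any measure on the contours in place of $\nu$.

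It follows that $\tr\sM_j=2\Delta$ for all $s$. Thus the $\sV_j$ are traceless, and $\det\sL_j=1$ is conserved. The symmetry of the contours and of $f_k$ under complex conjugation shows that the vector field \eqref{ode} is traceless and Hermitian on polygons. Hence it is tangent to $(\mathbb S^2)^N$ and the solution is global. The sum $\sum_j\dot\sS_j$ telescopes to zero.

\emph{The function $\Psi$.} Let $\sQ(s,\zeta)$ be the matrix \eqref{Qdef} of the polygon at $x=0$, so that
\[
\sV_0(\lambda)=\frac1{2\pi}\sum_{|k|\le K}\oint_{\partial R_k}f_k(\zeta)\,\sQ(s,\zeta)\,\kappa(\zeta,\lambda)\,\dd\zeta .
\]
For $|\xi|<K+\frac14$ and $\lambda$ off the contours, solve $\dot G=\sV_0G$, $G(0)=I$. Then $\det G=1$, and $\sM_0G=G\sM_\circ$ by \eqref{dlax}. Set $f=f_k$ in $R_k$ and $f=0$ for $|y|>y_0$. By the Plemelj formula, $\sV_0-if\sQ$ has the same boundary values on both sides of each edge. Since
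\[
\partial_s\big(Ge^{-isf\sQ_\circ}\big)=(\sV_0-if\sQ)\,Ge^{-isf\sQ_\circ},
\]
the same is true of $Ge^{-isf\sQ_\circ}$. Taking $s=1$ and using \eqref{fprop}, we see that
\[
\Psi(0,\lambda):=\begin{cases}G(1,\lambda)\,\sM_\circ^{-n_k},&\lambda\in R_k,\\ G(1,\lambda)\,e^{2itP^2\sQ_\circ},&|y|>y_0,\end{cases}
\]
is continuous across all edges, and therefore analytic. We extend it to $x\in\mathbb R$ by \eqref{lin} for the final polygon. Since $n_0=0$, $\sV_0(0)=0$ and $i\partial_\lambda\sV_0(0)=\dot{\mathbf x}_0\cdot\sigma$, the identities \eqref{sym} hold.

\emph{The bounds.} We have $\Psi(2\pi n_k,\lambda)=G(1,\lambda)$ in $R_k$, and $W(0,\lambda)=G(1,\lambda)$ for $|y|>y_0$. So (a) and (b) follow once $|\sV_0+\sV_0^*|\le C(1+t)$, because this gives $|G(1,\lambda)|\le C_t$. By symmetry $\sV_0(\lambda)^*=-\sV_0(\bar\lambda)$, and
\[
\kappa(\zeta,\lambda)-\kappa(\zeta,\bar\lambda)=\sum_{l\in\mathbb Z}\Big(\frac1{\zeta-lN/2-\lambda}-\frac1{\zeta-lN/2-\bar\lambda}\Big).
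\]
A translated rectangle $R_k-lN/2$ at distance at least one from $\lambda$ therefore contributes at most
\[
\frac{C(1+t)|y|}{1+|k-lN/2-\lambda|^2}.
\]
The integers $k-lN/2$ are distinct, so these terms sum to at most $C(1+t)$. There are at most $C$ other rectangles. Their Cauchy integrals are bounded by $C(1+t)$ uniformly up to the contour, since $f_k\sQ$ is analytic and bounded on a fixed neighbourhood of $\partial R_k$.
\end{proof}

\subsection{The integrator and convergence analysis}
It remains to discretize $\ell$ and the auxiliary time.

\paragraph{Scheme for the approximation of $\X(t)$ and $\T(t)$:}
Let $q=\lceil C(1+t)\log N\rceil$, with $C$ sufficiently large in terms of $\alpha$.
\begin{enumerate}
\item From the samples $\T_0(jh)$ compute $\Delta$, the rectangles $R_k$ and the phases \eqref{fk}. Replace $\nu$ by the measure $\hat\nu$ given by $q$-point Gauss--Legendre quadrature on panels of length $1/m$, and let $\hat\ell$ be the resulting functional.
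\item Integrate \eqref{ode}, with $\hat\ell$ in place of $\ell$, over $0\le s\le1$ by $q$ equal steps of the Taylor method of degree $q$.
\item Take real parts of the Pauli coordinates and normalize the edge directions. Return the resulting polygon $\X^N$, with edge length $h$, and its tangent $\T^N$.
\end{enumerate}

We count exact complex arithmetic operations, comparisons, roundings and evaluations of elementary functions. Gauss--Legendre nodes and weights are regarded as tabulated.

\begin{proposition}\label{cost}
The scheme returns the edge directions and the first vertex of the polygon in Prop.~\ref{poly} with error at most $N^{-2}$. It can be carried out in $C(1+t)^4N\log^6N$ operations.
\end{proposition}
\begin{proof}See Appendix~\ref{appB} for the error and Appendix~\ref{appC} for the cost.\end{proof}

\subsubsection*{Convergence analysis of the full method}
\begin{theorem}[Global convergence]\label{main}
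Let $\T_0\in\cB_\alpha$ and $t\ge0$, and let $(\X,\T)$ be the solution of Cor.~\ref{rough}. Let $N\ge N_0(\alpha)$ be a power of two. The scheme uses $N$ values of $\T_0$ and at most $C(1+t)^4N\log^6N$ operations. There is $v_N\in\mathbb R$ with $|v_N|\le Cd(\T_0,\T_0^h)$ such that
\begin{align*}
\|\X(t,\cdot+v_Nt)-\X^N\|_{L^\infty}&\le e^{C(1+t)}\,N^{-1}\log N,\\
\|\T(t,\cdot+v_Nt)-\T^N\|_{L^2}&\le e^{C(1+t)}\,N^{-1/2}\log N,
\end{align*}
where $C$ depends only on $\alpha$. In particular $(\X^N,\T^N)\to(\X(t),\T(t))$ in $L^\infty\times L^2$. If $\T_0$ is piecewise Lipschitz, both estimates hold with $v_N=0$ and $C$ depending on $\T_0$.
\end{theorem}
\begin{proof}
By Cor.~\ref{rough}, Thm.~\ref{comp} applies to the polygon of Prop.~\ref{poly} and the exact solution. Here $K=N/8$, and $\delta_1\le C/N$ by \eqref{sample}. Together with Prop.~\ref{cost} this gives the two estimates. Removing the shift adds at most $|v_N|t$ to the first error and, by Lemma~\ref{iso}, at most $C(|v_N|t)^{1/2}$ to the second. Finally $v_N\to0$ by \eqref{sample}, and $v_N=\mathcal O(1/N)$ for piecewise Lipschitz data.
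\end{proof}

\begin{remark}
The shift does not affect the filament as a subset of $\mathbb R^3$. It accounts for small loops of $\T_0$ between two samples, which change $\theta$ and make the curve slide along itself. A similar sliding is exhibited in \cite[Theorem 2]{JS12}.
\end{remark}

\begin{proposition}[Optimality]\label{lower}
Fix $t\ge0$ and consider a deterministic algorithm which reads at most $N$ values of $\T_0$, possibly adaptively. Its worst-case errors over piecewise constant data in $\cB_\alpha$ are at least $cN^{-1}$ for $\X(t)$ in $L^\infty$ and at least $cN^{-1/2}$ for $\T(t)$ in $L^2$, even if arbitrary shifts are allowed.
\end{proposition}
\begin{proof}
Run the algorithm on a constant map $\mathbf a$. Some half-open interval of length $\pi/N$ contains no sample point. On it, replace $\mathbf a$ by a unit vector at angle $1$ from $\mathbf a$. The new data lie in $\cB_\alpha$ and produce the same output. Since $\int\T\,\dd x$ is conserved, the new solution satisfies
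\[
\|\T(t)-\mathbf a\|_{L^2}^2=2\int_0^{2\pi}(1-\T\cdot\mathbf a)\,\dd x=\frac{2\pi(1-\cos1)}N,\qquad |\X(t,x+2\pi)-\X(t,x)-2\pi\mathbf a|\ge\frac cN
\]
for every $x$. The output therefore has the stated error for one of the two solutions.
\end{proof}

Reading a value costs an operation. An $L^2$-accuracy $\epsilon$ thus requires at least $c\epsilon^{-2}$ operations, and Thm.~\ref{main} attains this bound up to a power of $\log(1/\epsilon)$.

\section{Concluding remarks}
We have shown that Schr\"odinger maps with jumps, and vortex filaments with corners, can be computed at the best possible rate with a cost almost proportional to the number of samples. The method and its analysis both come from the boundedness of $P(\lambda)-\lambda$. This bound is conserved by the flow and remains available when the mass of the Hasimoto transform is infinite.

Our results concern complexity in exact arithmetic. We have not implemented the scheme, and have not optimized the logarithms or the dependence on $\alpha$, which will matter in practice. Antipodal jumps are not covered. The solution we approximate is the limit of smooth solutions described in Cor.~\ref{rough}, and we make no claim of uniqueness among all weak solutions.

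\begin{appendices}
\section{Proof of Lemma~\ref{bessel}}\label{appA}
Let $B$ be the best constant in the inequality for the given maps and measure. It is finite because $|Z(x,\zeta)|\le C|Z(0,\zeta)|$ on $[0,2\pi]$. For an interval $I$ of length at least one, let $z_I$ be the $L^2(\rho)$-norm of $Z(0,\cdot)$ restricted to $\{\Re\zeta\in I\}$. For a bounded scalar function $a$, let
\[
Z_I[a]=\int_{\Re\zeta\in I}a(\zeta)Z(\cdot,\zeta)\,\dd\rho .
\]
By Cauchy--Schwarz and the definition of $B$,
\begin{align}\label{ZI}
\|Z_I[a]\|_{L^\infty}\le C|I|^{1/2}\|a\|_\infty z_I,\qquad \|\cA Z_I[a]\|_{L^2}\le B\|a\|_\infty z_I .
\end{align}

We expand the square of the left-hand side of the lemma and use a Whitney decomposition of the $(\Re\zeta_1,\Re\zeta_2)$-plane. Let $w_0$ be the least power of two with $w_0\ge4y_0$. By \eqref{ZI}, pairs of equal or adjacent dyadic intervals of length $w_0$ contribute at most $Cz_{\mathbb R}^2$. The remainder is a union of products $I\times I'$ of dyadic intervals of a common length $w$, with $w_0\le w\le2K$, whose centres satisfy $2w\le|\xi_I-\xi_{I'}|\le3w$.

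Fix such a pair. Let $\lambda=\xi_I+iw$, and put $\mathcal QZ=\tilde\sQ(x,\lambda)Z-Z\sQ(x,\lambda)$ and $\mathcal E=\mathcal Q-\cA$. By \eqref{Qdef} and Lemma~\ref{iso},
\[
\mathcal Q_x=-i\lambda[\cA,\mathcal Q],\qquad |\mathcal Q|\le C,\qquad \|\mathcal E\|_{L^2}\le Cw^{-1/2}.
\]
For $Z_j=Z(\cdot,\zeta_j)$ it follows that
\[
i\partial_x\langle\mathcal QZ_1,Z_2\rangle=\big\langle\big((\zeta_1-\lambda)\mathcal Q\cA-(\bar\zeta_2-\lambda)\cA\mathcal Q\big)Z_1,Z_2\big\rangle .
\]
Substituting $\mathcal Q=\cA+\mathcal E$ gives
\begin{align}\label{ident}
(\zeta_1-\bar\zeta_2)\langle\cA Z_1,\cA Z_2\rangle=i\partial_x\langle\mathcal QZ_1,Z_2\rangle-(\zeta_1-\lambda)\langle\mathcal E\cA Z_1,Z_2\rangle+(\bar\zeta_2-\lambda)\langle\mathcal EZ_1,\cA Z_2\rangle .
\end{align}
On our pair of intervals $|\zeta_1-\xi_I|+|\bar\zeta_2-\xi_{I'}|\le3w/2$. A geometric series therefore yields
\[
\frac1{\zeta_1-\bar\zeta_2}=\sum_ra_r(\zeta_1)\overline{b_r(\zeta_2)},\qquad \sum_r\|a_r\|_\infty\|b_r\|_\infty\le\frac2w .
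\]
Multiply \eqref{ident} by this series and integrate in $\zeta_1$, $\zeta_2$ and $x$. By \eqref{ZI}, the boundary term contributes at most $Cz_Iz_{I'}$. Since $|\zeta_1-\lambda|+|\bar\zeta_2-\lambda|\le Cw$, each of the other two terms contributes at most $C\|\mathcal E\|_{L^2}\,Bw^{1/2}z_Iz_{I'}\le CBz_Iz_{I'}$.

For each $w$ we have $\sum z_Iz_{I'}\le Cz_{\mathbb R}^2$, and there are at most $C\log K$ values of $w$. Hence $B^2\le C(1+B)\log K$, which gives $B\le C\log K$. \qed

\section{Proof of the error bound in Proposition~\ref{cost}}\label{appB}
For arbitrary complex matrices $\sS_j$, let $\Phi_{ab}=\sL_{b-1}\cdots\sL_a$ for $0\le b-a\le N$, so that $\sM_a=\Phi_{a,a+N}$. We measure this family in the norm
\[
\|\Phi\|=\max_{a,b}\sup_{\lambda\in\mathbb R}|\Phi_{ab}(\lambda)| .
\]
The supremum may be restricted to $|\lambda|\le N/4$ by periodicity. For a polygon $\|\Phi\|=1$.

We record three facts. First, the $\Phi_{ab}$ are trigonometric polynomials of exponential type at most $2\pi$. By Bernstein's inequality they and their derivatives are bounded by $C\|\Phi\|$ on $|y|\le y_0+1$. Second, $|\sS_j|\le\|\Phi\|$, as one sees by taking $\lambda=N/4$. Both facts apply also to differences of two families. Third, if $\|\Phi\|\le4$, then changing each $\sS_j$ by at most $\epsilon\le c/N$ changes $\Phi$ by at most $CN\epsilon$. This follows by expanding the products.

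Consider \eqref{ode} with $\hat\ell$. By \eqref{dlax} and $\sM_b\Phi_{ab}=\Phi_{ab}\sM_a$, the family solves the closed quadratic system
\[
\dot\Phi_{ab}(\lambda)=\int\kappa(\zeta,\lambda)\Big[\sM_b(\zeta)\big(\Phi_{ab}(\lambda)-\Phi_{ab}(\zeta)\big)-\big(\Phi_{ab}(\lambda)-\Phi_{ab}(\zeta)\big)\sM_a(\zeta)\Big]\dd\hat\nu(\zeta).
\]
For real $|\lambda|\le N/4$ and $\zeta$ on the contours we have $|\kappa|\le C|\zeta-\lambda|^{-1}+C|\zeta|^{-1}$. The singularity at $\zeta=\lambda$ is cancelled by the differences in the bracket. Gauss weights are positive, so $\hat\nu$ has variation at most $C(1+t)$ on each rectangle. The right-hand side is thus given by a bilinear map of norm at most
\[
\Theta=C(1+t)\log N .
\]
Consequently a solution starting with $\|\Phi\|\le2$ is holomorphic on the complex disc $|s|<1/(4\Theta)$, and satisfies $\|\Phi\|\le4$ there. For $q\ge8\Theta$, Cauchy's estimate shows that one Taylor step of degree $q$ and length $1/q$ commits an error at most $C2^{-q}$ in each $\sS_j$. This is an error at most $CN2^{-q}$ in $\Phi$.

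By Lemma~\ref{rungs}, the integrand of $\ell(F)$ is analytic within distance $2/m$ of each panel. The standard error bound for Gauss quadrature gives
\[
|\ell(F)-\hat\ell(F)|\le C(1+t)e^{-cq}\sup_{\mathbb R}|F|
\]
for trigonometric polynomials $F$ of type at most $2\pi$. So the exact solution of \eqref{ode} solves the above quadratic system up to a defect of norm at most $C(1+t)N^2e^{-cq}$.

As long as the numerical and the exact family are within distance one, Gronwall's inequality bounds this distance by $Cq\,e^{C\Theta}N^2e^{-cq}$. For $q\ge C\Theta$ this is at most $N^{-3}/(1+t)$, which closes the induction over the steps. The velocity $\hat\ell(\sM_0-\Delta)$ of $\mathbf x_0$ is an affine function of $\Phi$ with Lipschitz constant $C(1+t)$. The same estimates therefore give an error at most $CN^{-3}$ for $\mathbf x_0$. The final normalization changes the errors by a bounded factor. \qed

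\section{Fast computation of the polygon flow}\label{appC}
Let $z=e^{ih\lambda}$. Then $\Phi_{ab}$ is a Laurent polynomial in $z$ of degree at most $b-a$, and we write $[\Phi_{ab}]_r$ for its coefficients. Using the FFT, the products $\Phi_{ab}$ over all dyadic blocks $[a,b)\subset[0,N)$ are computed from the bottom up in $\mathcal O(N\log^2N)$ operations. At $s=0$ this gives the coefficients of $\Delta$.

\paragraph{Preparation of $\hat\ell$.}
All quadrature nodes, and all test points used to select the $\xi_k$, have the form $k+\zeta'$. Here $k$ is an integer and $\zeta'$ ranges over a set of $\mathcal O(q)$ offsets. Since $e^{ihrk}=e^{2\pi irk/N}$, one FFT per offset evaluates $\Delta$ at all these points.

Next we compute $\theta$ and $P(iy_0)$ in $\mathcal O(N)$ operations. Parallel transport across the $j$-th jump takes $\chi_{j-1}$ to the unit vector $\chi_j$ which is a positive multiple of $(I+\sS_j)\chi_{j-1}$. Along the geodesic, $\chi$ is a positive combination of these two vectors. Hence, with the principal logarithm,
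\[
P(\lambda)=\lambda+\frac{i}{2\pi}\sum_{j=1}^N\operatorname{Log}\frac{\langle\psi(jh),\chi_j\rangle}{\langle\psi(jh),\chi_{j-1}\rangle}.
\]
Starting from $iy_0$, we follow $p$ from node to node, each time choosing the nearest solution of $\cos2\pi p=\Delta$. For large $m$ this is the correct branch, because $|p'|\le C$ and the solutions are uniformly separated by Lemma~\ref{rungs}. We then know the weights of $\hat\ell$. A further FFT per offset gives the moments $\hat\ell(z^r)$, $|r|\le N$. The whole preparation costs $\mathcal O(qN\log N+N\log^2N)$ operations.

\paragraph{Evaluation of the vector field.}
We need $\hat\ell(\sM_j)$ for all $j$. To each dyadic block $[a,b)$ we attach the matrix moments of the complementary product,
\[
\mathsf C^{ab}_r=\hat\ell\big(z^r\,\Phi_{b,a+N}\big),\qquad |r|\le b-a .
\]
For the full block, $\mathsf C^{0N}_r=\hat\ell(z^r)I$. If $n$ is the midpoint of $[a,b)$, then $\Phi_{n,a+N}=\Phi_{b,a+N}\Phi_{nb}$ and $\Phi_{b,n+N}=\Phi_{an}\Phi_{b,a+N}$. Therefore
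\[
\mathsf C^{an}_r=\sum_{r'}\mathsf C^{ab}_{r+r'}[\Phi_{nb}]_{r'},\qquad \mathsf C^{nb}_r=\sum_{r'}[\Phi_{an}]_{r'}\,\mathsf C^{ab}_{r+r'},\qquad |r|,|r'|\le\frac{b-a}2 .
\]
After reversing one index these are Toeplitz products, which cost $\mathcal O((b-a)\log N)$ operations. At the leaves,
\[
\hat\ell(\sM_j)=\sum_{r=\pm1}\mathsf C^{j,j+1}_r\,[\sL_j]_r .
\]
One evaluation of the vector field thus takes $\mathcal O(N\log^2N)$ additions and multiplications.

\paragraph{The Taylor steps.}
This evaluation involves no division by the unknowns, so it can be performed in the ring $\mathbb C[s]/(s^{q+1})$, where an operation costs $\mathcal O(q^2)$. In this ring, $q$ Picard iterations produce the Taylor polynomial of degree $q$. There are $q$ steps, so the total cost is $\mathcal O(q^4N\log^2N)=\mathcal O((1+t)^4N\log^6N)$. This completes the proof of Prop.~\ref{cost}. \qed
\end{appendices}

\end{document}
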